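\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\negl}{\operatorname{negl}}
\newcommand{\ssum}{\sideset{}{^*}\sum}

\title{Randomly coloring every graph with $\Delta+1$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Single-Flaw dynamics is a Markov chain on $k$-colorings that recolors one vertex at a time and tolerates conflicts at one vertex. Vardi showed that it mixes rapidly on graphs of maximal degree $\Delta$ and logarithmic pathwidth if $k\ge(1+\epsilon)\Delta$. We show that it mixes rapidly on every graph for every $k\ge\Delta+1$, with an exponent that does not depend on $\Delta$. This is the whole range in which all graphs of maximal degree $\Delta$ are colorable. It extends below the threshold $\Delta+2$ recently established for the Glauber dynamics.
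\end{abstract}

\section{Introduction}

A proper $k$-coloring of a graph $G=(V,E)$ gives each vertex one of $k$ colors so that no edge is monochromatic. If $G$ has maximal degree $\Delta$, the greedy algorithm finds such a coloring whenever $k\ge\Delta+1$. We ask whether a Markov chain that recolors one vertex at a time can find a \emph{random} one under the same hypothesis.

The most studied chain is the Glauber dynamics, which repeatedly gives a random vertex a random color that none of its neighbors has. Jerrum~\cite{Jerrum} proved rapid mixing for $k>2\Delta$, and Vigoda~\cite{Vigoda} for $k>11\Delta/6$. The constant was lowered in~\cite{CDMPP,CV,LO,Yang}, and Boban et al.~\cite{Boban} reached $(1+\epsilon)\Delta$ for large $\Delta$. Mizgerd~\cite{Miz} has now proved Jerrum's conjecture that $\Delta+2$ colors suffice. The last two papers also report an independent proof of the conjecture by Shao and Shi.

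The Glauber dynamics can go no further. With $\Delta+1$ colors there are \emph{frozen} colorings, in which no vertex can change. The Single-Flaw dynamics of Vardi~\cite{Vardi} can leave them, because it also visits colorings whose monochromatic edges all meet one vertex. Vardi proved that it mixes rapidly if $k\ge(1+\epsilon)\Delta\ge\Delta+2$ and $G$ has pathwidth $O(\log n)$.

\subsection{Results}

We remove both the restriction on the pathwidth and the surplus of colors.

\begin{theorem}\label{thm:main} (Informal)
On every graph with $n$ vertices and maximal degree $\Delta$, and for every $k\ge\Delta+1$, the Single-Flaw dynamics mixes in time polynomial in $n$ and $k$. The exponent is an absolute constant.
\end{theorem}

This gives a polynomial time almost uniform sampler for $(\Delta+1)$-colorings. The proof uses flaws only to exchange the colors of two adjacent vertices, so it also applies to chains that stay on proper colorings.

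\begin{corollary}\label{cor:swap} (Informal)
For every graph and every $k\ge\Delta+1$, the Glauber dynamics mixes rapidly once it is also allowed to exchange the colors at the two ends of an edge. Vigoda's flip dynamics mixes rapidly in the same range.
\end{corollary}

Table~\ref{table} compares these results with earlier ones. The new case is $k=\Delta+1$, with no bound on the degree. For $k\ge\Delta+2$, Mizgerd's relaxation time $n\Delta^{O(1)}$ has a better dependence on $n$ than ours.

No theorem for all graphs can include $k=\Delta$. The clique $K_{\Delta+1}$ has no $\Delta$-coloring, and on an even cycle the Single-Flaw dynamics does not connect the two proper $2$-colorings. We do not settle whether the chain mixes rapidly for $k=\Delta\ge3$ on graphs without $K_{\Delta+1}$.

\begin{table}[ht]
\centering\small
\caption{Rapid mixing for $k$-colorings.}\label{table}
\begin{tabular}{llll}
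\hline
Graphs & Colors & Dynamics & Reference\\ \hline
all & $k>2\Delta$ & Glauber & \cite{Jerrum}\\
all & $k>11\Delta/6$ & flip, Glauber & \cite{Vigoda}\\
pathwidth $O(\log n)$ & $k\ge(1+\epsilon)\Delta$ & Single-Flaw & \cite{Vardi}\\
treewidth $O(1)$ & $k\ge\Delta+2$ & Glauber & \cite{Heinrich}\\
$\Delta\ge\Delta_0(\epsilon)$ & $k\ge(1+\epsilon)\Delta$ & Glauber & \cite{Boban}\\
all & $k\ge\Delta+2$ & Glauber & \cite{Miz}\\ \hline
all & $k\ge\Delta+1$ & Single-Flaw, flip & Here\\ \hline
\end{tabular}
\end{table}

\subsection{Techniques}

A \emph{Kempe tree} is a component of a two-colored subgraph that is a tree. Our one substantial outside tool is Mizgerd's three-color inequality (Theorem~\ref{thm:three}). His computation shows that the chain which flips Kempe trees has a spectral gap, and it remains valid for $k=\Delta+1$. The work is to replace flips of large trees by local changes. Canonical paths do this at a cost of $\Delta^{O(\log\Delta)}$, as in~\cite{Miz}, which settles the case $\Delta\le e^{\sqrt{\log n}}$.

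For larger $\Delta$ we borrow several more ideas from~\cite{Miz}. A large tree can be charged to smaller ones if the color counts on its boundary fluctuate. This is seen by marking vertices at random times, at rates that depend on their degrees. Fluctuations come from vertices with many available colors, a vertex with a sparse neighborhood should have many available colors, and almost-cliques need separate treatment. We prove the forms of these statements that we need.

With $\Delta+1$ colors a vertex may have no second color to take. We therefore do not cut trees at arbitrary vertices, and instead determine what the trees look like. Suppose that a function $f$ varies very little under local changes. Then the measure with density $f^2$ is almost invariant under every local reversible chain, and we are free to design such chains. Our main device is a chain that moves one color around the almost-cliques and spreads it nearly independently (Section~\ref{sec:spread}). Alternating it with switching arguments, we double the guaranteed number of available colors until it is linear in $\Delta$ (Section~\ref{sec:avail}). It follows that almost always every Kempe tree either has a fluctuating boundary or is small (Section~\ref{sec:shape}). A small tree can be expensive to flip only if it is correspondingly unlikely, so the remaining flips can be routed with polynomial congestion (Section~\ref{sec:paths}).

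\subsection{Related work}

Heinrich~\cite{Heinrich} improved Vardi's result for bounded treewidth to $k\ge\Delta+2$. Fewer than $\Delta$ colors suffice for some sparse families, such as planar graphs of large degree~\cite{HVV}. On general graphs, approximate counting is hard for even $k$ with $4\le k<\Delta$~\cite{GSV}.

For $k=\Delta+1$, flips of two-colored components connect all colorings~\cite{LM}. On a connected graph with $\Delta\ge3$, single recolorings connect those that are not frozen~\cite{FJP}. Bonamy, Bousquet and Perarnau~\cite{BBP} study frozen colorings and their effect on the Glauber dynamics. Wang, Yoshida and Zhang~\cite{WYZ} analyze the Wang--Swendsen--Koteck\'y dynamics, which flips components of every size, on chordal and outerplanar graphs. Their results include cases where the Glauber dynamics is not ergodic.

We also use several standard ideas. The decomposition into almost-cliques goes back to Reed~\cite{Reed}, and the charge of a random map is taken from work on the algorithmic local lemma~\cite{AIS}. The recursion in Lemma~\ref{lem:spread} is of Kirkwood--Salsburg type. The sum over trees in Lemma~\ref{lem:shape} is bounded as in cluster expansions~\cite{KP}.

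\section{Preliminaries}

Let $|V|=n$ and $[k]=\{1,\dots,k\}$. We always assume $k\ge\Delta+1$. We write $N(v)$ and $N[v]$ for open and closed neighborhoods, and $N(W)=\bigcup_{v\in W}N(v)$. The number of adjacent pairs in $W\times W'$ is $e(W,W')$. Logarithms are natural.

\subsection{Colorings}

A coloring is \emph{singly-flawed} if it is not proper and some vertex meets all its monochromatic edges. Let $\C_p$ and $\C_{sf}$ be the sets of proper and singly-flawed $k$-colorings, and let $\mu$ be uniform on $\C_p$.

A color is \emph{available} at $v$ if no neighbor of $v$ has it, and \emph{repeated} at $v$ if at least two do. Let $a(v)$ be the number of available colors; in a proper coloring these include the color of $v$. If $m_c$ neighbors have color $c$, then
\begin{equation}\label{eq:avail}
a(v)\ge1+\sum_c\max(m_c-1,0).
\end{equation}
So fewer than $a(v)$ colors are repeated at $v$, and fewer than $2a(v)$ neighbors carry them. Also, every singly-flawed coloring is one recoloring away from a proper one, whence $|\C_{sf}|\le kn|\C_p|$.

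Let $\sigma\in\C_p$ and let $\alpha$ be a pair of colors. An \emph{$\alpha$-component} is a component $T$ of $G[\sigma^{-1}(\alpha)]$. \emph{Flipping} $T$ exchanges its two colors and gives a proper coloring $\sigma^T$. If $T$ is a tree we call it a \emph{Kempe tree}, and regard $\alpha$ as part of its data. A \emph{move} is a flip of a Kempe tree with at most two vertices. Thus a move recolors a vertex or exchanges the colors on an edge.

\begin{lemma}\label{lem:connect}
Two proper colorings that differ on $m$ vertices are joined by at most $m(m+1)$ moves that change only those vertices.
\end{lemma}
\begin{proof}
Suppose $v$ does not have its target color $c$. Its neighbors of color $c$ do not have their target colors either. Recolor each such neighbor $u$ with $a(u)\ge2$. By~\eqref{eq:avail}, no color is repeated at the remaining ones. If none remains, give $c$ to $v$. If one remains, exchange its color with that of $v$. If two or more remain, then $a(v)\ge2$. In that case recolor $v$, give its old color to each of them, and give $c$ to $v$. Repeat with the next vertex.
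\end{proof}

\subsection{Markov chains and rapid mixing}

The mixing time $\tau(\delta)$ of a chain is the number of steps after which it is within total variation distance $\delta$ of stationarity from every start. We use the standard spectral bound.

\begin{theorem}[{\cite[Chapters 12--13]{LP}}]\label{thm:gap}
Let $P$ be a lazy symmetric chain on $\Omega$. Suppose that every real function $F$ on $\Omega$ satisfies
\[
\min_{c\in\mathbb R}\sum_\omega(F(\omega)-c)^2\le R\sum_{\omega,\omega'}P(\omega,\omega')(F(\omega)-F(\omega'))^2 .
\]
Then the chain converges to the uniform distribution, and $\tau(\delta)\le\lceil2R\log(|\Omega|/\delta)\rceil$.
\end{theorem}

Fix $f:\C_p\to\mathbb R$. The \emph{energy} of a family $\mathcal F$ of pairs $(\sigma,T)$, with $T$ a Kempe tree of $\sigma$, is
\[
\sum_{(\sigma,T)\in\mathcal F}\mu(\sigma)\,(f(\sigma)-f(\sigma^T))^2 .
\]
Let $Y_\Lambda$ be the energy of all pairs with $|T|\le\Lambda$. Then $\En=Y_2$ is the energy of the moves.

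\subsection{The three-color inequality}

Flipping the $\alpha$-components of $\sigma$ in all possible ways gives a Boolean cube of colorings. On this cube $f$ has a Fourier expansion $\sum_Sx_S\chi_S$, where $S$ ranges over sets of $\alpha$-components. By Parseval's identity,
\begin{equation}\label{eq:parseval}
4\sum_{S\ni T}x_S^2\quad\text{is the average of }(f(\sigma)-f(\sigma^T))^2\text{ over the cube.}
\end{equation}

Now let $H$ be a $3$-colorable graph with vertex masses $m_v>0$, in which some vertices are marked. Put $b_v=(3-\deg_Hv)/2$, and write $m_T,b_T$ for sums over $T$. A Kempe tree is \emph{unmarked} if all its vertices are. If $S$ contains an unmarked tree, let $T_S$ be one of least mass, with ties broken in favor of larger $b_T$. Define $L_\alpha\chi_S=\chi_S/m_{T_S}$ for such $S$, and $L_\alpha\chi_S=0$ otherwise. We write $\sum^*$ for $\sum_\alpha\E_\sigma\sum_S$, where $\sigma$ is a uniform proper coloring and $S$ contains an unmarked tree.

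\begin{theorem}[{Mizgerd \cite[Observation 2.3 and Proposition 2.4]{Miz}}]\label{thm:three}
For all $H$, masses and marks as above, and every function $f$ on the proper $3$-colorings of $H$,
\[
\E\Big[\Big(\sum_\alpha L_\alpha f\Big)^2\Big]\ \ge\ \ssum \frac{b_{T_S}}{m_{T_S}^2}\,x_S^2 .
\]
\end{theorem}

The left side is at most $3\sum_\alpha\E[(L_\alpha f)^2]$, so
\begin{equation}\label{eq:three}
\ssum\frac{b_{T_S}-3}{m_{T_S}^2}\,x_S^2\le0 .
\end{equation}
We apply these inequalities to $G$ by choosing a triple $\Gamma=\alpha\cup\{g\}$ of colors and conditioning on the color classes outside $\Gamma$. What remains is a uniform $3$-coloring of $H=G[\sigma^{-1}(\Gamma)]$. For an $\alpha$-tree $T$, the value of $b_T$ in $H$ is $b_{T,g}=(|T|+2-\partial_gT)/2$, where $\partial_gT$ counts the edges from $T$ to color $g$. At most $(k-3)|T|+2$ edges leave $T$, so
\begin{equation}\label{eq:bsum}
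\sum_{g\notin\alpha}b_{T,g}\ge|T|/2+k-3 .
\end{equation}

\section{Single-Flaw dynamics}

The chain of~\cite{Vardi} has state space $\Omega=\C_p\cup\C_{sf}$. With probability $1/2$ it stays put. Otherwise it picks $v\in V$ and $c\in[k]$ uniformly, and gives $c$ to $v$ if the result lies in $\Omega$. It is lazy and symmetric. Our main estimate concerns proper colorings only.

\begin{lemma}\label{lem:main}
There is an absolute constant $C$ such that $\Var_\mu f\le(nk)^C\En$ for every graph, every $k\ge\Delta+1$ and every $f:\C_p\to\mathbb R$.
\end{lemma}

It implies the formal version of our theorem.

\begin{maintheorem}
There is an absolute constant $C$ such that, for every graph with $n$ vertices and maximal degree $\Delta$, every $k\ge\Delta+1$ and every $0<\delta<1$, the Single-Flaw dynamics is irreducible and
\[
\tau(\delta)\le(nk)^C\big(1+\log\delta^{-1}\big).
\]
\end{maintheorem}

If $k\le2$, then $\C_p$ is a point or a cube whose edges are moves, and Lemma~\ref{lem:main} follows from~\eqref{eq:parseval}. If $k\ge3$, attach new leaves until every original vertex has degree $k-1$. All colorings of $G$ have equally many extensions, so viewing $f$ as a function on the new graph preserves its variance. It does not increase $\En$, because distinct moves that change original vertices restrict to distinct moves of $G$. So until Section~\ref{sec:mix} we assume that
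\[
k=\Delta+1\le n,\qquad\text{and every degree is $1$ or $\Delta$.}
\]

\subsection{Flipping Kempe trees}

The following lemma adapts the argument of~\cite{Miz} for constant degree.

\begin{lemma}\label{lem:crude}
We have $\Var_\mu f\le4kY_{8k}$, and $Y_\Lambda\le(\Lambda k)^{O(\log\Lambda)}\En$ for $\Lambda\ge2$.
\end{lemma}
\begin{proof}
Use unit masses and no marks. Put $L=\sum_\alpha L_\alpha$ and $L_\Gamma=\sum_{\alpha\subset\Gamma}L_\alpha$. For disjoint pairs, $L_\alpha$ and $L_{\alpha'}$ commute and are positive semidefinite. Breaking ties for $T_S$ by a fixed rule only weakens Theorem~\ref{thm:three}. With~\eqref{eq:bsum} it gives, in $L^2(\mu)$,
\[
\|Lf\|^2\ge\sum_\Gamma\|L_\Gamma f\|^2-(k-3)\sum_\alpha\|L_\alpha f\|^2\ge\frac12\ssum\frac{x_S^2}{|T_S|}=\frac12\langle f,Lf\rangle .
\]
The kernel of $L$ consists of the constants, by Lemma~\ref{lem:connect}. Hence $\Var_\mu f\le2\langle f,Lf\rangle$.

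Summing~\eqref{eq:three} over $\Gamma$ gives $\langle f,Lf\rangle\le4k\sum^*x_S^2/|T_S|^2$. The terms with $|T_S|>8k$ contribute at most $\langle f,Lf\rangle/2$. The others contribute at most $kY_{8k}$, by~\eqref{eq:parseval}. This proves the first claim.

If $3\le|T|\le\Lambda$, choose $v\in T$ such that all components of $T-v$ have size at most $|T|/2$. It has two neighbors in $T$, so by~\eqref{eq:avail} it has an available color outside $\alpha$. Give it this color, flip the components of $T-v$ in turn, and give $v$ its color in $\sigma^T$. This takes at most $\Lambda+1$ flips. From any one of them we can recover $(\sigma,T)$ by naming $\alpha$, the vertex $v$ (at most $\Lambda k$ choices), and one of the two colorings of $T$. Cauchy--Schwarz gives $Y_\Lambda\le\En+2(\Lambda+1)\Lambda k^3Y_{\Lambda/2}$. Now iterate.
\end{proof}

This proves Lemma~\ref{lem:main} when $\Delta\le e^{\sqrt{\log n}}$ or $n$ is bounded. From now on $n$ is large and $\Delta>e^{\sqrt{\log n}}$. Thus every fixed positive power of $\Delta$ exceeds every fixed power of $\log n$. Put
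\[
\ell=\log n/\log\Delta\in[1,\sqrt{\log n}\,].
\]

\subsection{Trees with a fluctuating boundary}

For an $\alpha$-tree $T$ define
\[
\varphi(T)=k^{-2}\sum_{u\notin T}|N(u)\cap T|\cdot\#\{c\notin\alpha\cup\{\sigma(u)\}: c\text{ is available at }u\}.
\]
This is unchanged by flips of $\alpha$-components. Let $Y^\gamma$ be the energy of the pairs with $\varphi(T)<\gamma|T|$. We show that only these trees and small trees matter. The random marks and the two-color switches used here come from~\cite[Section 1.3]{Miz}.

Fix $A\ge1$, an integer $\kappa$ and a number $\Lambda$ with
\begin{equation}\label{eq:params}
3A\le\kappa\le\log n,\qquad\Lambda\ge(10^4A\kappa^{-1}\log n)^2 .
\end{equation}
Put $\theta_0=A/\kappa$ and $\psi(b,\lambda)=\min\{b^2/\lambda,\ |b|/\sqrt\Lambda\}$. Consider at most $n$ pairs $(n_j,b_j)$ with $n_j\ge1$, $|b_j|\le n^2$ and $b_j\le3n_j/2$. For $0\le\theta\le\theta_0$ let $\lambda_j=n_j-\theta b_j\ge n_j/2$. Order the indices by increasing $\lambda_j$. Ties are broken by any fixed rule if $\theta=0$, and by decreasing $b_j$ otherwise. Define
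\[
\omega_j(\theta)=\frac{W_j}{\lambda_j^2},\qquad
W_j=\int_0^\infty\frac{t^{\kappa-1}}{(\kappa-1)!}\,e^{-\lambda_jt}\prod_{i\text{ before }j}(1-e^{-\lambda_it})\,dt .
\]
Then $\omega_j\le\lambda_j^{-\kappa-2}$, with equality for the first index.

\begin{lemma}\label{lem:mono}
If all $n_j\ge\Lambda$, then
\[
\sum_j\omega_j(\theta_0)(b_j-3)\ \ge\ \sum_j\omega_j(0)\Big(b_j+\frac A4\psi(b_j,n_j)-4\Big).
\]
\end{lemma}
\begin{proof}
Put $F_j=b_j+\frac\kappa4(\theta_0-\theta)\psi(b_j,\lambda_j)-4+\theta/\theta_0$. We show that $\sum_j\omega_jF_j$ is nondecreasing in $\theta$.

The order changes finitely often. The weight of each position in the order is continuous, and among tied indices the earlier positions have larger weights. Just after a tie, the larger $b_j$ come first. At fixed $\lambda_j$, the value $F_j$ increases with $b_j$, since $A\le\sqrt\Lambda$. So the sum can only jump upward.

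Between these points, number the indices in order. Put
\[
u_j=\frac{b_j}{\lambda_j},\quad Z=\sum_j\omega_j,\quad Q=\sum_j\frac{\omega_jb_j^2}{\lambda_j},\quad
N_j=-\lambda_j\frac{\partial W_j}{\partial\lambda_j},\quad N_{ji}=\lambda_i\frac{\partial W_j}{\partial\lambda_i}\ge0\ \ (i<j).
\]
The function $W_j$ is homogeneous of degree $-\kappa$, and $\sum_jW_j$ decreases in each $\lambda_i$. Therefore
\[
\sum_{i<j}N_{ji}=N_j-\kappa W_j,\qquad\sum_{j>i}N_{ji}\le N_i .
\]
Also $\omega_j'=2u_j\omega_j+\lambda_j^{-2}\big(N_ju_j-\sum_{i<j}N_{ji}u_i\big)$. Using $2u_iu_j\le u_i^2+u_j^2$ and $\lambda_i\le\lambda_j$, we get
\[
\sum_j\omega_j'b_j\ge\sum_j\frac{u_j^2}{\lambda_j}\Big(N_j-\frac{N_j-\kappa W_j}2-\frac{N_j}2\Big)=\frac\kappa2Q .
\]
The integral for $N_j$ is that for $W_j$ with an extra factor $\lambda_jt$. Split it at $\lambda_jt=h:=100\log n$. Since $e^{-h/2}2^{\kappa+1}\kappa\le n^{-40}$, this gives $N_j/\lambda_j^2\le h\omega_j+n^{-40}Z$. The same bounds on sums of the $N_{ji}$ now yield
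\[
\sum_j|\omega_j'b_j|\le3hQ+\frac Zn,\qquad
\sum_j|\omega_j'|\le3h\sum_j\omega_j|u_j|+\frac Zn\le5h\sqrt{QZ/\Lambda}+\frac Zn .
\]
Finally, $|F_j-b_j|\le4+A|b_j|/(4\sqrt\Lambda)$, and almost everywhere
\[
F_j'\ge\frac\kappa A-\Big(\frac\kappa4+\frac A{4\sqrt\Lambda}\Big)\frac{b_j^2}{\lambda_j}.
\]
By~\eqref{eq:params}, $h/\sqrt\Lambda\le\kappa/(100A)$. Altogether,
\[
\Big(\sum_j\omega_jF_j\Big)'\ge\frac\kappa5Q+\frac\kappa{2A}Z-\frac\kappa{5A}\sqrt{QZ}\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:reduce}
There is an absolute constant $C_*$ such that the following holds. If $0<\gamma\le1$, $A=\lceil C_*/\gamma\rceil$, and \eqref{eq:params} is satisfied, then for every $\Lambda'\ge1$,
\[
Y_{\Lambda'}\le n^{O(1)}(\Lambda')^{\kappa}\,(Y_\Lambda+Y^\gamma).
\]
\end{lemma}
\begin{proof}
In~\eqref{eq:three} take $m_v=1-\theta_0b_v\ge1/2$, and mark each vertex independently with probability $1-e^{-tm_v}$. Average over the marks, integrate against $t^{\kappa-1}dt/(\kappa-1)!$, and sum over the triples of colors. This gives
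\[
\ssum x_S^2\sum_{g\notin\alpha}\sum_{T\in S}\omega_{T,g}(\theta_0)(b_{T,g}-3)\le0 .
\]
Here $S$ ranges over sets containing a tree, $T$ ranges over the trees in $S$, and the weights are defined by the pairs $(|T|,b_{T,g})$. By~\eqref{eq:parseval}, the sets containing a tree of size at most $\Lambda$ contribute at most $n^{O(1)}Y_\Lambda$ in absolute value. Call the other sets \emph{large}, and apply Lemma~\ref{lem:mono} to them. The weight $\omega_T=\omega_{T,g}(0)$ depends only on $S$ and $T$, and $\sum_gb_{T,g}\ge0$. Hence
\begin{equation}\label{eq:fluct}
\ssum_{S\text{ large}}x_S^2\sum_{T\in S}\omega_T\Big(\frac A4\bar\psi_T-4\Big)\le n^{O(1)}Y_\Lambda,
\end{equation}
where $\bar\psi_T$ is the average of $\psi(b_{T,g},|T|)$ over $g\notin\alpha$.

Fix two colors $g,g'\notin\alpha$, and let $W$ be the set of isolated vertices of the $\{g,g'\}$-colored subgraph. Recoloring $W$ with these colors gives a cube on which the $\alpha$-components are fixed. Put $v=e(T,W)$ and $\Psi=\psi(b_{T,g},|T|)+\psi(b_{T,g'},|T|)$. We claim that the mean of $\Psi$ on this cube is $\Omega(v/|T|)$.

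If $v\ge8|T|$, then $\partial_gT+\partial_{g'}T\ge v$ forces one of the two values of $|b|$ to be at least $v/8$. Suppose $v<8|T|$. The difference $\partial_gT-\partial_{g'}T$ is a constant plus a weighted sum of independent signs with variance at least $v$. By symmetry and the Paley--Zygmund inequality, one of the two values of $|b|$ is at least $\sqrt v/8$ with constant probability. In both cases the claim follows from $|T|\ge\Lambda$.

On the same cube,
\[
\E[x_S^2\Psi]\ge\tfrac12\E[x_S^2]\,\E[\Psi]-2(\max\Psi)\Var(x_S).
\]
By Parseval's identity, the expectation of $\sum_S\Var(x_S)$ is the expected variance of $f$ on this cube, which is at most $\En\le Y_\Lambda$. The sum of $v$ over all pairs $\{g,g'\}$ is $k^2\varphi(T)$. So~\eqref{eq:fluct} remains true with $\bar\psi_T$ replaced by $c\,\varphi(T)/|T|$, for an absolute $c>0$.

Take $C_*=20/c$. The sets containing a tree with $\varphi(T)<\gamma|T|$ contribute at most $n^{O(1)}Y^\gamma$ in absolute value. For every other large $S$ the bracket is at least $1$. If such an $S$ has a tree of size at most $\Lambda'$, then $\sum_T\omega_T\ge n^{-2}(\Lambda')^{-\kappa}$. The lemma follows from~\eqref{eq:parseval}.
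\end{proof}

\subsection{Negligible sets and almost-cliques}

Suppose that Lemma~\ref{lem:main} is false. Then there is a sequence of instances with $n\to\infty$ and
\[
\E_\mu f=0,\qquad\E_\mu f^2=1,\qquad\En=n^{-\omega(1)}.
\]
We work along this sequence. Let $\nu$ be the probability measure $f^2\mu$. We write $\negl$ for a quantity that is $n^{-\omega(1)}$, and call a set $B$ \emph{negligible} if $\nu(B)=\negl$. All our estimates are uniform in the vertices, colors and sets involved, so we may take polynomially many unions.

By Cauchy--Schwarz, the sum of $|\nu(\sigma)-\nu(\sigma')|$ over all moves is $\negl$. By Lemma~\ref{lem:connect}, so is the sum over all pairs that differ on at most three vertices.

A \emph{switching} on $B\subseteq\C_p$ is a random map $B\to\C_p$ that changes at most three vertices. Its \emph{charge} is $\max_{\sigma'}\sum_{\sigma\in B}\Pr[\sigma\mapsto\sigma']$. If a switching of charge $\zeta$ maps $B$ into $B'$, then
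\begin{equation}\label{eq:switch}
\nu(B)\le\zeta\,\nu(B')+\negl .
\end{equation}
Let $B^+$ be the set of proper colorings within Hamming distance $3\lceil\log^2n\rceil$ of $B$. Applying~\eqref{eq:switch} $\lceil\log^2n\rceil$ times gives the following.

\begin{lemma}\label{lem:iterate}
If there is a switching on $B^+$ of charge at most $1/2$, then $B$ is negligible.
\end{lemma}

We fix a large absolute constant $M$, and then a constant $\eta>0$ that is small in terms of $M$. We write $C_M$ for constants that depend only on $M$. Let $t_0=\Delta^{0.01}$. A \emph{scale} is a number $t=2^it_0\le\eta\Delta$ with $i\ge0$ an integer, and we write $D=Mt$.

\paragraph{Cliques.} The function $d(x,y)=\Delta+1-|N[x]\cap N[y]|$ satisfies the triangle inequality. It equals $|N[x]\setminus N[y]|$ if $x$ has degree $\Delta$. The \emph{sparsity} of such a vertex is $s_x=\Delta^{-1}\sum_{z\in N(x)}d(x,z)$, and leaves have sparsity $\Delta$. At most $s_x\Delta$ edges leave $N[x]$, so at most $2s_x$ vertices $y\notin N[x]$ have $d(x,y)\le\Delta/2$.

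Fix a scale. Suppose $s_x,s_y\le D$ and $d(x,y)\le\Delta/2$. By Markov's inequality some common neighbor is within $5D$ of both, so $d(x,y)\le10D$. Hence $d\le\Delta/2$ is an equivalence relation on the vertices of sparsity at most $D$. For each class choose a representative $x_K$, and call $K=\{y:d(x_K,y)\le100D\}$ a \emph{clique}, although it need not be complete. Vertices in cliques are \emph{dense}. Vertices of different cliques are at distance more than $\Delta/3$. The triangle and Markov inequalities give, for $y\in K$,
\begin{equation}\label{eq:clique}
\begin{gathered}
|K\cap N(x_K)|\ge0.99\Delta,\qquad s_y\le202D,\qquad|K\setminus N[y]|\le2s_y,\\
y\text{ has at most }3s_y\text{ neighbors in other cliques.}
\end{gathered}
\end{equation}

\paragraph{Atoms.} A vertex is \emph{tiny} if its sparsity is at most $Mt_0$. Given a coloring, the tiny vertices of one color in one clique form an \emph{atom}, and every other vertex is an atom by itself. This partition does not depend on the scale. Let $I(y)$ be the atom of $y$. Put $\bar s_y=\max(s_y,Mt_0)$, and let $\bar s_I$ be its common value on an atom $I$. We order atoms by increasing $\bar s_I$, with ties broken by least vertex. A tiny atom $I\ni x$ has
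\[
|I|\le3Mt_0,\qquad|N(I)\setminus N[x]|\le30M^2t_0^2=o(\Delta).
\]
Call a dense vertex \emph{shared} if another vertex of its clique has the same color.

\begin{lemma}\label{lem:atoms}
The following events are negligible.
\begin{enumerate}
\item[(a)] At a given scale, some clique has more than $\Delta/100$ shared vertices.
\item[(b)] Some atom has more than $(\log n)/1000$ vertices.
\item[(c)] For a given $W\subseteq V$, we have $\sum_{y\in W}e^{2|I(y)|/\ell}>C(|W|+t_0)$. Here $C$ is absolute.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix $K$ and let $B$ be the event. On $B^+$ there are at least $\Delta/101$ shared vertices in $K$. So $N[x_K]\cup K$ uses at most $k+2D-\Delta/202$ colors, and each $y\in K$ has $a(y)\ge\Delta/300$. Give a random shared vertex $y$ a random available color. To reverse this we name $y$ and a vertex of $K\setminus N[y]$ that has its old color. The charge is $O(D/\Delta)\le1/2$.

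(b) Work at scale $t_0$. By (a), we may assume throughout the next two arguments that each clique has at most $\Delta/50$ shared vertices. Fix $y\in K$ with $|I(y)|=j\ge5$, and pick a random pair $y_1,y_2\in I(y)\setminus\{y\}$. At least $\Delta/2$ unshared vertices $z\in K$ are adjacent to both and have a color that is repeated at neither. Pick one at random, with color $c$. Give $z$ one of its $a(z)-1\ge1$ other available colors at random, and give $c$ to $y_1$ and $y_2$.

Now $|I(y)|=j-2$. To reverse the switching we name $z$ and $c$. The color $c$ is now repeated at $z$ and $a(z)$ has not increased, so by~\eqref{eq:avail} the choices of $c$ are offset by the random recoloring of $z$. The charge is thus at most $4/\binom{j-1}2\le20/j^2$. If $j>(\log n)/1000$, then $\lfloor j/4\rfloor$ applications of~\eqref{eq:switch} give a negligible bound.

(c) Let $n_j$ count the $y\in W$ with $|I(y)|=j$, and put $\beta_j=|W|e^{-3(j-300)}+\log^4n$. For $300<j\le\log n$, let $B$ be the event that $n_j>\beta_j$ and $n_{j-2}\le\beta_{j-2}$. One recoloring changes these counts by $O(j)$, so on $B^+$ we have $n_j\ge\beta_j/2$ and $n_{j-2}\le1.5e^6\beta_j$. Apply the switching of (b) at a random $y$ counted by $n_j$. The charge is at most $80e^6/j^2\le1/2$. So $n_j\le\beta_j$ for all $j$, outside a negligible set. Sum over $j$, noting that (b) gives $e^{2j/\ell}\le\Delta^{0.002}$.
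\end{proof}

A coloring is \emph{$t$-good} if $a(y)\ge\min(t,s_y/M)$ for all $y$ that are not tiny. In particular, $a(y)\ge t$ if $y$ is not dense. Let $\G_t$ be the set of $t$-good colorings that avoid the event (a) at scale $t$.

\subsection{Spreading a color}\label{sec:spread}

Fix a scale $t$. For $y$ not tiny put $p_y=2/\min(t,s_y/M)$. Then $p_y=2/t$ if $y$ is not dense, and $p_y\le404M/s_y$ if it is. For an atom $I\subseteq K$, let $F(I)$ be the set of vertices of $K$ that are not tiny, come after $I$, and have no neighbor in $I$. By~\eqref{eq:clique},
\begin{equation}\label{eq:follow}
\sum_{y\in F(I)}p_y\le808M,\qquad p_y\cdot\#\{I:y\in F(I)\}\le808M .
\end{equation}
Let $c_0=e^{-2416M}/2000$ and $q=4/(c_0\Delta)$. The \emph{weight} $w(R)$ of a set $R$ of atoms is a product. Each vertex $y\in R$ that is not dense contributes $p_y$. Each clique meeting $R$, in which the atoms of $R$ are $I,y_1,\dots,y_r$ in order, contributes $(1+808M)q\prod_ip_{y_i}$ if all $y_i\in F(I)$, and $0$ otherwise. By~\eqref{eq:follow}, for every atom $I\subseteq K$,
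\begin{equation}\label{eq:wsum}
\sum_{R\text{ in }K,\ R\ni I}w(R)e^{2|R|}\le C_M/\Delta .
\end{equation}

\begin{lemma}\label{lem:spread}
Let $\Pi$ be a set of $m$ colors, $1\le m\le\log^7n$. There is a measure $\tilde\nu$ on $\C_p$ with the following properties.
\begin{enumerate}
\item[(i)] For every $B$, we have $\nu(B\cap\G_t)\le\tilde\nu(B)+(m-1)\nu(\G_t^c)+\negl$.
\item[(ii)] For every partition $\mathcal A$ and all sets $R_g\subseteq\mathcal A$, $g\in\Pi$,
\[
\tilde\nu(\text{the atoms are }\mathcal A,\text{ and each }R_g\text{ has color }g)\le\nu(\text{the atoms are }\mathcal A)\prod_{g\in\Pi}w(R_g).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $g\in\Pi$ and call the colors outside $\Pi$ \emph{ordinary}. The first $g$-colored atom of a clique, if there is one, is its \emph{head}. Let $\mathcal M_g\supseteq\G_t$ be the set of colorings in which:
\begin{itemize}
\item each $g$-colored vertex $y$ outside the heads has at least $1/p_y$ ordinary available colors;
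\item each clique has at least $0.97\Delta$ one-vertex atoms whose color is ordinary or $g$.
\end{itemize}

\emph{The chain.} We use two kinds of step. A \emph{refresh} of a vertex $y$ that is not tiny acts only under the following conditions: its color is ordinary or $g$; the color $g$ and at least $1/p_y$ ordinary colors are available at $y$; and, if $y$ is dense, its clique has a $g$-colored atom before $y$. It gives $y$ a uniform available color that is ordinary or $g$. A \emph{sweep} refreshes all these vertices in a fixed order.

A \emph{hop} picks one of the $n'$ cliques $K$ uniformly, and each atom $J\subseteq K$ with probability $1/(2\Delta)$. With probability $1/2$ it sets $c=\sigma(J)$, and otherwise it picks $c\in[k]$ uniformly. It acts only if the $g$-colored vertices of $K$ form one atom $I$, and $c$ and $\sigma(J)$ are ordinary. It then gives $c$ to $I$ and $g$ to $J$, provided that the result is proper and has the same atoms. If $c=\sigma(J)$, we also require $I$ or $J$ to be a single vertex. If $n'=0$, hops are omitted.

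Both steps are symmetric kernels that preserve the atoms and the classes of the other colors of $\Pi$. They never recolor a neighbor of a vertex that keeps color $g$, so they preserve $\mathcal M_g$. In $\mathcal M_g$, a sweep fixes the heads. It leaves any other vertex $y$ with color $g$ with probability at most $p_y$, given the past. For dense $y$ this probability is zero unless $y\in F(I)$ for a head $I$.

A refresh is a move, and a hop can be made of moves, as follows. If $c\ne\sigma(J)$, recolor $I$ and then $J$, one vertex at a time. Otherwise one of the two atoms is a vertex $z$. If $z$ has at most one neighbor in the other atom, the hop consists of flips of trees of size at most two. If it has more, give $z$ a third color using~\eqref{eq:avail}, recolor the other atom, and give $z$ its final color. The hop can be recovered from any coloring on this path by naming $O(1)$ vertices and colors. Hence $\|\nu P-\nu\|_1=\negl$ for every composition $P$ of polynomially many steps.

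\emph{A head is likely to leave.} A \emph{round} is a sweep followed by a hop. Let $I\ni x$ be the head of $K$ at the start of a round. We find a set $Z$ of at least $\Delta/2$ one-vertex atoms in $K\cap N(x)$, all with ordinary colors. If $a(x)\le\Delta/100$, take those whose color is not repeated at $x$ and is absent from $(N(I)\cup K)\setminus N[x]$; each $z\in Z$ can then use $c=\sigma(z)$. If $a(x)>\Delta/100$, take all of them; each can use any of the at least $\Delta/200$ ordinary colors absent from $N(I)\cup K$.

The sweep changes neither $N(I)$ nor any tiny vertex. So if $I$ is the only $g$-colored part of $N(z)\cup K$ after the sweep, the head hops to $z$ with probability at least $1/(1000\Delta n')$.

For an atom $J$ of another clique put
\[
\rho(z,J)=|N(z)\cap J|+2\sum_{y\in N(z)\cap F(J)}p_y,\qquad\rho(K,J)=\frac1\Delta\sum_{z\in K}\rho(z,J).
\]
No neighbor of $x$ receives $g$. The sum of $p_y$ is at most $400M$ over the vertices of $N(z)\setminus N[x]$ that are not dense, and at most $808M$ over $F(I)$. Using $1-p\ge e^{-2p}$, we see that the sweep clears $z$ in the above sense with probability at least $e^{-2416M}(1-\sum_J\rho(z,J))$, where $J$ runs over the other heads. So $I$ stops being a head with probability at least
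\[
\frac{c_0}{n'}\Big(1-2\sum_J\rho(K,J)\Big).
\]
By~\eqref{eq:clique} and~\eqref{eq:follow}, the sums over all atoms $J$ and over all cliques $K$ satisfy
\[
\sum_J\rho(K,J)\le C_MD,\qquad\sum_K\rho(K,J)\le C_M(D+t_0^2)/\Delta\le1/4 .
\]

\emph{The heads spread out.} Start anywhere in $\mathcal M_g$. For a set $R$ of atoms in distinct cliques, let $h_i(R)$ be the probability that all of them are heads after $i$ rounds. Write $K_I$ for the clique of $I$. Then
\begin{multline*}
h_{i+1}(R)\le\Big(1-\frac{c_0|R|}{2n'}\Big)h_i(R)+\frac{2c_0}{n'}\sum_{I\in R}\sum_J\rho(K_I,J)\,h_i(R\cup\{J\})\\
+\frac1{2\Delta n'}\sum_{I\in R}h_i(R\setminus\{I\}),
\end{multline*}
where $J$ runs over the atoms of the cliques not met by $R$. Suppose $h_i(R)\le\zeta q^{|R|}$ for all $R$. For nonempty $R$ and small $\eta$ we get
\[
h_{i+1}(R)\le\zeta q^{|R|}\Big(1-\frac{c_0|R|}{n'}\Big(\frac12-2C_MDq-\frac18\Big)\Big)\le\zeta q^{|R|}\Big(1-\frac{c_0}{4n'}\Big).
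\]
Initially we may take $\zeta=q^{-n}$. So after polynomially many rounds $h_i(R)\le q^{|R|}$ for all $R$.

Let $P_g$ consist of these rounds and one more sweep. Suppose that any set $R$ of atoms ends with color $g$. In each clique, the first atom of $R$ is the head or lies in $F(I')$ for the head $I'$. Summing over the heads with~\eqref{eq:follow} shows that this has probability at most $w(R)$.

\emph{Several colors.} Start from $\nu$. For each $g\in\Pi$ in turn, restrict the measure to $\mathcal M_g$ and apply $P_g$. The result $\tilde\nu$ satisfies (ii). Each of the first $m-1$ stages increases the $\ell^1$ distance from $\nu$ by at most $\nu(\G_t^c)+\negl$. In the last stage the restriction commutes with $P_g$, so it removes nothing from $\G_t$. This gives (i).
\end{proof}

\subsection{Available colors}\label{sec:avail}

We now show that $\G_t^c$ is negligible at every scale. Two vertices are \emph{near} if their distance $d$ is at most $\Delta/10$, and \emph{far} otherwise. Let $v$ have degree $\Delta$. Its neighborhood contains $s_v\Delta$ ordered nonadjacent pairs. So either $v$ has at least $s_v/4$ far neighbors, or its near neighbors form at least $s_v\Delta/2$ such pairs.

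Fix $1\le h\le j\le\Delta/1000$. A neighbor $x$ of $u$ is \emph{obstructed} if all of the following hold:
\begin{itemize}
\item $a(x)<h$, and $x$ has exactly one neighbor $y\ne u$ of color $\sigma(u)$;
\item $a(y)<h\,d(u,x)/\Delta$, and $\sigma(x)$ is repeated at $y$.
\end{itemize}
Call $u$ \emph{free} if $a(u)\ge2j+2$, or if at most $\Delta/20$ of its neighbors are obstructed.

\begin{lemma}\label{lem:repeat}
There is an absolute constant $C_0$ such that the following holds for $s\ge C_0j^2/h$. Suppose $a(v)\le j$ on $B^+$. Suppose also that either
\begin{enumerate}
\item[(i)] $v$ has at least $s$ free far neighbors in every coloring of $B^+$, or
\item[(ii)] the near neighbors of $v$ form at least $s\Delta$ ordered nonadjacent pairs.
\end{enumerate}
Then $B$ is negligible.
\end{lemma}
\begin{proof}
We give a switching of charge $O(j^2/(hs))$ and apply Lemma~\ref{lem:iterate}. After the switching, $O(j)$ colors are available at $v$, and $O(j)$ of its neighbors carry repeated colors.

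(i) Pick $u$ at random among the at least $s/2$ free far neighbors whose color $r$ is not repeated at $v$. We will give $u$ a color held by another neighbor of $v$, and change nothing else in $N[v]$. In reverse there are then $O(j)$ choices for $u$ and $O(j)$ for $r$.

If $a(u)\ge2j+2$, at least $a(u)/2$ suitable colors are available at $u$, and we use a random one. Since $r$ remains available at $u$, this case contributes $O(j/s)$ to the charge.

Otherwise $u$ has degree $\Delta$ and $|N(u)\setminus N[v]|>\Delta/10$. At least $\Delta/30$ vertices $x$ in this set are not obstructed and have a color $g$ that is neither repeated at $u$ nor available at $v$. Pick one at random, and give $g$ to $u$. The pair $(u,x)$ has probability $O(1/(s\Delta))$. We repair $x$ by the first rule that applies; the conditions refer to the original coloring.
\begin{enumerate}
\item If $a(x)\ge h$, or $x$ has two neighbors of color $r$ besides $u$, give $x$ a random available color. In reverse there are at most $\Delta$ choices for $x$. In the first case the new color had probability at most $2/h$. In the second, $r$ is still repeated at $x$, so by~\eqref{eq:avail} the choices of $r$ are offset by the random recoloring. The contribution is $O(j^2/(hs))$.
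\item Otherwise give $r$ to $x$. Then $x$ is determined by $u$ and $r$. If $x$ has no other neighbor of color $r$, stop. If it has one, $y$, and $g$ is not repeated at $y$, give $g$ to $y$. Then $y$ is determined as well. The contribution is $O(j^2/(s\Delta))$.
\item In the remaining case give $r$ to $x$, and a random available color to $y$. In reverse there are at most $d(u,x)$ choices for $y\in N(x)\setminus N[u]$. As $x$ is not obstructed, the new color had probability at most $2\Delta/(h\,d(u,x))$. The contribution is $O(j^2/(hs))$.
\end{enumerate}

(ii) At least $s\Delta/2$ of the pairs $(u,u')$ have colors that are not repeated at $v$. For each, at least $\Delta/2$ common neighbors $z$ of $u,u',v$ have a color that is repeated at none of the three. Discard the triples in which $a(z)\le s/20$ and $\sigma(u)$ is repeated at $z$. There are at most $s\Delta^2/10$ of them, so at least $s\Delta^2/8$ triples remain.

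Pick one at random, and give the color of $z$ to $u$ and $u'$. Give $z$ the old color of $u$ if that was not repeated at $z$, and otherwise a random available color. In reverse there are $O(j)$ choices for $(u,u')$, at most $\Delta$ for $z$, and $O(j)$ for each unknown old color. The charge is $O\big(j(j+j^2/s)/(s\Delta)\big)=O(j^2/(s\Delta))$.
\end{proof}

To find free vertices we need to control the colors around a clique. Fix a scale $t$. A vertex $u$ is near to vertices of at most one clique, which we call $K(u)$. A clique $K$ is \emph{$r$-crowded} if at least $\Delta/100$ of its vertices have an $r$-colored neighbor in another clique. A color $r$ is \emph{bad for $v$} if $v$ has an $r$-colored neighbor $u$ for which $K(u)$ exists and is $r$-crowded. This depends only on the color class of $r$.

\begin{lemma}\label{lem:crowd}
Let $B_t$ be the event that some vertex has at least $t$ bad colors. If $t\le\Delta/\log^2n$, then $B_t\cap\G_t$ is negligible. At every scale, $\nu(B_t\cap\G_t)\le2\log^6n\cdot\nu(\G_t^c)+\negl$.
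\end{lemma}
\begin{proof}
For an atom $J$ in a clique other than $K$, let $\xi_J=|N(J)\cap K|$. By~\eqref{eq:clique}, $\xi_J\le E:=606D+9M^2t_0^2$ and $\sum_J\xi_J=O(D\Delta)$. Since $e^x\le1+2x$ on $[0,1]$,
\[
\mathbf 1[K\text{ is $r$-crowded}]\le e^{-\Delta/(100E)}\prod_J\Big(1+\frac{2\xi_J}E\,\mathbf 1[\sigma(J)=r]\Big).
\]
Multiply by $\mathbf 1[\sigma(u)=r]$, where $K=K(u)$, and note that $u$ lies in no other clique. Expand the product, apply Lemma~\ref{lem:spread}(ii) and~\eqref{eq:wsum}, and sum over $u\in N(v)$. It follows that any $i$ given colors of $\Pi$ are all bad for $v$ with $\tilde\nu$-measure at most $p^i$, where
\[
p=C_M\frac\Delta t\,e^{-\Delta/(100E)}.
\]
If $t\le\Delta/\log^2n$, then $p=\negl$, and we use Lemma~\ref{lem:spread}(i) with one color at a time.

Otherwise $E\le700Mt$, so $p\le t/(100k)$ for small $\eta$. Let $\Pi$ be a random set of $m=\lceil\log^6n\rceil$ colors, and let $i=\lceil mt/(2k)\rceil$. For each coloring in $B_t$, with probability at least $1/2$ some vertex has $i$ bad colors in $\Pi$. For fixed $\Pi$ this event has $\tilde\nu$-measure at most $n(emp/i)^i=\negl$. Apply Lemma~\ref{lem:spread}(i) and average over $\Pi$.
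\end{proof}

\begin{lemma}\label{lem:good}
At every scale, $\G_t^c$ is negligible.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:atoms}(a), we need only consider $t$-goodness. Passing from $B$ to $B^+$ changes each $a(x)$, and each number of bad colors, by $O(\log^2n)$.

\emph{The first scale.} With $h=1$ no vertex is obstructed. So Lemma~\ref{lem:repeat} with $j=2\Delta^{0.04}$ shows that, outside a negligible set, $a(u)\ge\Delta^{0.04}$ whenever $s_u\ge\Delta^{0.1}$.

Next take $h=t_0$ and $j=2t_0$. The vertices $u$ just considered are free. For any other $u$, an obstructed neighbor $x$ has $d(u,x)>\Delta/t_0$, and there are at most $s_ut_0=o(\Delta)$ of those. So every vertex is free. If $M\ge16C_0$, Lemma~\ref{lem:repeat} shows that $a(v)<t_0$ is negligible whenever $s_v>Mt_0$. This is $t_0$-goodness.

\emph{From $t$ to $2t$.} We use $h=t/2$ and sets $B\subseteq\G_t\setminus B_t$. On $B^+$, every vertex with fewer than $h$ available colors is dense, and every vertex has at most $2t$ bad colors. Call $u$ \emph{tame} if it has at most $\Delta/50$ far dense neighbors. Dense vertices are tame.

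We claim that a tame $u\in N(v)$ is free if its color $r$ is not bad for $v$. Let $x$ be an obstructed neighbor, with corresponding vertex $y$. Both are dense. At most $\Delta/50$ such $x$ are far from $u$, and the others lie in $K=K(u)$. Fewer than $\Delta/100$ of these have $y\notin K$. Consider those with $y\in K$. If $K\setminus\{u\}$ has two vertices of color $r$, then $x$ is nonadjacent to one of them, which leaves at most $808D$ possibilities. If it has only one, then $\sigma(x)$ is repeated at that vertex, which leaves at most $t$. This proves the claim.

Let $v$ be a vertex that is not tame, and take $j=11t$. When $a(v)\le j$, it has at least $\Delta/50-2j-2t$ free far neighbors. So by Lemma~\ref{lem:repeat} we may discard, at negligible cost, the colorings in which such a vertex has $a(v)<10t$.

Now let $v$ violate $2t$-goodness. Then $s_v>Mt$ and $a(v)<2t$. Take $j=3t$, so that the vertices that are not tame are free too. Either (ii) of Lemma~\ref{lem:repeat} holds with $s=Mt/2$, or (i) holds with $s=Mt/4-8t$. Both suffice for large $M$. Hence
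\[
\nu(\G_{2t}^c)\le\nu(\G_t^c)+\nu(B_t\cap\G_t)+\negl .
\]
Only $O(\log\log n)$ scales exceed $\Delta/\log^2n$. By Lemma~\ref{lem:crowd}, the errors are therefore multiplied by $n^{o(1)}$ in total.
\end{proof}

\subsection{The shape of Kempe trees}\label{sec:shape}

From now on $t>\eta\Delta/2$ is the largest scale. An edge is \emph{crossing} if its ends lie in two different cliques. Given a constant $\Theta\ge1$, a Kempe tree is \emph{short} if it meets at most $4\Theta\log n$ atoms.

\begin{lemma}\label{lem:shape}
There is an absolute $\gamma_0\in(0,1)$ such that the following holds for each fixed $\Theta$ and large $n$. Outside a set of $\nu$-measure $n^{4-\Theta}$, the coloring is in $\G_t$, all atoms have at most $\log n$ vertices, and every Kempe tree $T$ has these two properties.
\begin{enumerate}
\item[(i)] If $T$ is not short, then $\varphi(T)\ge\gamma_0|T|/\ell$.
\item[(ii)] If $T$ is short, and $F$ is a set of crossing edges of $T$ that is acyclic after each clique is contracted, then $\prod_{xy\in F}\Delta/\max(\bar s_x,\bar s_y)\le n^{O(\Theta)}$.
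\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\alpha$ and use Lemma~\ref{lem:spread} with $\Pi=\alpha$. By Lemma~\ref{lem:good} we may work with $\tilde\nu$. Fix a partition into atoms that avoids the events of Lemma~\ref{lem:atoms}(b) and (c). We use (c) for the cliques $K$, the sets $K\setminus N[y]$ and $N(y)$, and the set of neighbors of $y$ in other cliques.

A \emph{node} $X$ is either a vertex that is not dense or a nonempty set of atoms of one clique, together with a color from $\alpha$ for each atom. Its weight $w(X)$ is the product of the weights of its two color classes. Let $\|X\|$ be its number of atoms plus $1/\ell$ times its number of tiny vertices.

Consider the nodes that contain a given dense vertex $y$. If $y$ is not first in its color class, the first atom lies in $K\setminus N[y]$. Summing $p_ye^{2|I|/\ell}$ over the possible first atoms $I$ gives at most $p_yC(2s_y+t_0)\le C_M$. The later atoms, and the other color class, contribute a factor $C_M$ by~\eqref{eq:follow} and (c). So for each of the sets $W$ listed above,
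\begin{equation}\label{eq:nodes}
\sum_{y\in W\text{ dense}}\ \sum_{X\ni y}w(X)e^{2\|X\|}\le\frac{C_M}\Delta\sum_{y\in W}e^{2|I(y)|/\ell}\le C_1\frac{|W|+t_0}\Delta,
\end{equation}
where $C_1$ depends only on $M$.

Let $U$ be the set of vertices that are not dense, and put $\beta=4e^{1+2C_1}$. A \emph{skeleton} is a rooted tree of disjoint nodes, at most one per clique, in which each child is attached to its parent by a specified edge of $G$. Its \emph{value} is
\[
\prod_Xe^{\|X\|-\beta e(X,U)/t}\ \prod_y(\Delta/\bar s_y)^{1/4},
\]
where $y$ runs over the parent ends of the specified edges that are crossing.

We claim that the sum of value times $\prod w$, over the skeletons rooted at $X$, is at most $w(X)Z(X)$. Here $Z(X)=\beta/4$ for a node in $U$, and $Z(X)=e^{2\|X\|}$ otherwise. By induction on the depth, the sum is at most
\[
w(X)\exp\big(\|X\|-\beta e(X,U)/t+\Sigma\big),
\]
where $\Sigma$ sums $w(X')Z(X')$, times the factor for the edge, over all ways to attach one child $X'$. The children in $U$ contribute at most $e(X,U)\cdot2\cdot(2/t)(\beta/4)$, which cancels the negative term. If $X$ is in $U$, the other children contribute at most $2C_1$ by~\eqref{eq:nodes}. If not, they contribute at most $\sum_{y\in X}4C_1(\bar s_y/\Delta)^{3/4}$. This is at most $1$ per atom, since $\eta$ is small and a tiny atom has at most $3Mt_0$ vertices. The claim follows.

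The sum over all roots is $O(n)$. So the event that a skeleton of value greater than $n^\Theta$ appears in the coloring has $\tilde\nu$-measure $O(n^{1-\Theta})$. Exclude this event for every $\alpha$.

The atoms that meet a Kempe tree $T$ form nodes; let $\|T\|$ be the sum of their norms. Contract $T$ within each clique. Every spanning tree of the result gives a skeleton, and we can choose one that contains a given acyclic set $F$. A tiny vertex is at distance more than $90D$ from $U$, so it has at most $t_0/\eta$ neighbors there. A tiny atom therefore sends $o(t)$ edges to $U$. The bound on the value gives
\begin{equation}\label{eq:skeleton}
\frac{\|T\|}2+\frac14\sum_{xy\in F}\log\frac\Delta{\max(\bar s_x,\bar s_y)}\le\frac\beta t\,e(T,U)+\Theta\log n .
\end{equation}
If $T$ is short, then $e(T,U)\le4\Theta\Delta\log n$, and (ii) follows. If not, then $\|T\|>4\Theta\log n$, so~\eqref{eq:skeleton} gives $e(T,U)\ge t\|T\|/(4\beta)\ge t|T|/(4\beta\ell)$. Therefore
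\[
\varphi(T)\ge\big(e(T,U)-2|T|\big)\frac{t-3}{k^2}\ge\frac{\eta^2|T|}{20\beta\ell}.\qedhere
\]
\end{proof}

We call a coloring \emph{typical} if it has the properties in Lemma~\ref{lem:shape}.

\subsection{Canonical paths}\label{sec:paths}

\begin{lemma}\label{lem:paths}
The pairs $(\sigma,T)$ with $\sigma$ typical and $T$ short have energy at most $n^{O(\Theta)}\En$.
\end{lemma}

We construct a random path of moves from $\sigma$ to $\sigma^T$, and then bound its congestion. Atoms always refer to $\sigma$. Note that $|T|\le4\Theta\log^2n$.

\subsubsection{The phases of a path}

A vertex of $T$ is \emph{parked} while its color is outside $\alpha$. To park a vertex $y$ that is not tiny, give it a uniform available color outside $\alpha$. The path will touch at most $2|T|$ vertices, so by goodness there are always at least $1/p_y$ choices.

A \emph{tiny step} applies at a tiny vertex $y\in K$ that has two unparked neighbors in $T$. Let $J$ be the unparked part of $I(y)\cap T$. If $|J|\le2$, park $y$ alone, using~\eqref{eq:avail}. Otherwise choose a color $c\notin\alpha$ that is not repeated at $y$ and is absent from $(N(J)\cup K)\setminus N[y]$. If a neighbor $z$ of $y$ has color $c$, we require that $z$ lies in $K\setminus T$, is adjacent to all of $J$, and has not been touched. Such a color exists: at least $k/2$ colors are not repeated at $y$, and the other conditions exclude fewer than $\Delta/10$. As $a(z)\ge|J|\ge3$, we can give $z$ a color outside $\alpha\cup\{c\}$. Then give $c$ to the vertices of $J$, one at a time.

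To \emph{undo} a sequence of parking steps, run it backwards, but give the vertices of $T$ their colors in $\sigma^T$. The path has four phases.
\begin{enumerate}
\item Suppose that a component of the unparked part of $T$ has at least three vertices and contains a crossing edge with two tiny ends. Apply a tiny step at one of these ends, and repeat while possible.
\item Park all vertices of $T$ that are not dense. For each remaining crossing edge whose ends are not both tiny, park the end of larger sparsity.
\item Each unparked component $P$ now has at most two vertices or lies in one clique. Treat these in turn. In the first case flip $P$. In the second, park its vertices that are not tiny, and apply tiny steps within $P$ while possible. Flip the remaining components of $P$, which have at most two vertices. Then undo the parking in $P$.
\item Undo the first two phases.
\end{enumerate}
When a vertex is unparked, all its unparked neighbors in $T$ have been flipped. So every step is a move, and the path ends at $\sigma^T$. At any time at most eight tiny steps are in force in any one clique.

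For a clique $K$ touched in the first two phases, let $s_K$ be the least $\bar s_y$ among its vertices parked in those phases. We claim that
\begin{equation}\label{eq:cost}
\prod_K\Delta/s_K\le n^{O(\Theta)}.
\end{equation}
Indeed, $K$ can choose an incident crossing edge of $T$ whose two ends have $\bar s\le s_K$. Direct it away from $K$. The directed cycles among the cliques are disjoint and have length at least two. From each, drop the choice made by the clique with the largest $s_K$. What remains is acyclic and carries at least half of $\sum_K\log(\Delta/s_K)$. Now apply Lemma~\ref{lem:shape}(ii).

\subsubsection{The congestion of a move}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Fix $\alpha$, a time, and a coloring $\sigma'$. By Cauchy--Schwarz it suffices to show that the probabilities of being at $\sigma'$ at this time, summed over $(\sigma,T)$, total at most $n^{O(\Theta)}$.

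The \emph{record} of a clique lists its parked vertices that are not tiny, with their colors in $\sigma$. It also lists, in order, its tiny steps in force. Each is described by $y$ and, where applicable, by $c$ and $z$. Given $\sigma'$, the record determines the parked vertices of the clique. Indeed, once the later steps are reversed, the vertices parked with color $c$ are exactly the tiny vertices of that color in $K$. The record of a parked vertex that is not dense is the vertex itself.

Let the \emph{mass} of a record be $\prod p_y$ over its parked vertices that are not tiny. The probability of reaching $\sigma'$ with given records is at most the product of their masses.

Single out the clique, if any, in which the current tiny step or the current component $P$ of the third phase is being treated. The possible choices of this clique and its record have total mass $n^{O(1)}$. Every other nonempty record parks a vertex and comes from the first two phases. For such a record in a clique, multiply the mass by $(s/\Delta)^{40}$, where $s$ is the least $\bar s_y$ among the vertices it parks. By~\eqref{eq:cost}, this loses a factor of at most $n^{O(\Theta)}$ in total.

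After this change, the records that park a given vertex have total mass $O(1/\Delta)$. For a vertex that is not dense, this holds as $p_y=2/t$. For records with no tiny step, the new mass is at most $C_M$ times the product of the weights $w$ of the two color classes, and~\eqref{eq:wsum} applies. For records with a tiny step, $s=Mt_0$, and the factor $(s/\Delta)^{40}$ outweighs their total original mass $O(\Delta^{26})$.

Now reconstruct $T$. Initially one vertex of $T$ is known, at the cost of a factor $n$, and so are the vertices parked by the special record. Repeatedly add all neighbors of known vertices whose color in $\sigma'$ lies in $\alpha$; these belong to $T$. When there are none, examine the least unexamined neighbor of the known set that is not itself known. Either declare that it is not parked, or specify the record that parks it and add all the vertices which that record parks.

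Since $T$ is connected, this finds $T$ and all the records. They determine $\sigma$ up to a flip of $T$. The number of examinations is at most $|N(T)|\le8\Theta\Delta\log n$. So the total mass of all sequences of decisions is at most
\[
\big(1+O(1/\Delta)\big)^{8\Theta\Delta\log n}=n^{O(\Theta)}.\qedhere
\]
\end{proof}

\subsection{Mixing time}\label{sec:mix}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We continue with the supposed sequence of counterexamples. Let $\gamma=\gamma_0/\ell$, so that $A=O(\ell)$ in Lemma~\ref{lem:reduce}. Apply that lemma with $\kappa=3A$, $\Lambda=\log^3n$ and $\Lambda'=8k$. Since $(8k)^\kappa=n^{O(1)}$, Lemma~\ref{lem:crude} gives
\[
1=\Var_\mu f\le4kY_{8k}\le n^{O(1)}\big(Y_{\log^3n}+Y^\gamma\big).
\]
If $\ell\ge\log\log n$, then $Y_{\log^3n}\le n^{O(1)}\En$ by Lemma~\ref{lem:crude}. Otherwise apply Lemma~\ref{lem:reduce} again, with $\kappa=\lfloor\log n/\log\log n\rfloor$, $\Lambda=\log n$ and $\Lambda'=\log^3n$. In both cases
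\[
1\le n^{C_2}\big(Y_{\log n}+Y^\gamma\big),
\]
where the absolute constant $C_2$ does not depend on $\Theta$.

Take $\Theta=C_2+10$. The two families on the right are closed under $(\sigma,T)\mapsto(\sigma^T,T)$. By Lemma~\ref{lem:shape}(i), if $(\sigma,T)$ is in one of them and $\sigma$ is typical, then $T$ is short. So Lemma~\ref{lem:paths} covers the pairs in which $\sigma$ or $\sigma^T$ is typical. A coloring has at most $nk$ Kempe trees, so the other pairs have energy at most $4nk\cdot n^{4-\Theta}$. We conclude that $1\le n^{O(1)}\En+o(1)$. This contradicts $\En=n^{-\omega(1)}$.
\end{proof}

We now return to an arbitrary graph with $k\ge\Delta+1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F:\Omega\to\mathbb R$, and let $f$ be its restriction to $\C_p$. For each $\omega\in\C_{sf}$ choose a proper coloring $\omega^*$ that differs from it at one vertex. Each proper coloring is chosen at most $kn$ times, so
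\[
\sum_{\omega\in\Omega}(F(\omega)-\E_\mu f)^2\le(1+2kn)\,|\C_p|\Var_\mu f+2\sum_{\omega\in\C_{sf}}(F(\omega)-F(\omega^*))^2 .
\]
A recoloring is one transition of the chain. An exchange on an edge is two transitions, through a coloring in which only that edge is monochromatic. Each transition serves $O(1)$ moves and has probability $1/(2kn)$. So Lemma~\ref{lem:main} gives the hypothesis of Theorem~\ref{thm:gap} with $R=(nk)^{O(1)}$. Finally, $\log|\Omega|\le n\log k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:swap}]
By Lemma~\ref{lem:main} and Theorem~\ref{thm:gap}, a lazy symmetric chain on $\C_p$ mixes in time $\poly(n,k)(1+\log\delta^{-1})$ if it makes each move with probability at least $1/\poly(n,k)$. The lazy versions of both chains have this property.
\end{proof}

\section{The sampling algorithm}

Given $0<\delta<1$, put $\delta_1=\delta/(8(kn+1))$. Start from a greedy coloring, and run the Single-Flaw dynamics for the number of steps that Theorem~\ref{thm:main} prescribes for $\delta_1$. Return the final state if it is proper, and otherwise start again. After $\lceil2(kn+1)\log(2/\delta)\rceil$ unsuccessful runs, return the greedy coloring. This is the rejection scheme of~\cite{Vardi}.

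\begin{theorem}
For every graph and every $k\ge\Delta+1$, the algorithm runs in time polynomial in $n$, $k$ and $\log\delta^{-1}$. Its output is within total variation distance $\delta$ of a uniform proper $k$-coloring.
\end{theorem}
\begin{proof}
Proper colorings have stationary probability at least $1/(kn+1)$. So each run succeeds with probability at least $1/(2(kn+1))$, and all runs fail with probability at most $\delta/2$. Conditioned on success, the output is within $2\delta_1(kn+1)=\delta/4$ of $\mu$.
\end{proof}

\end{document}
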